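\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewenvironment{proof}{\noindent{\bf Proof:} }{\hfill$\blacksquare$\par\medskip}

\newcommand{\Hess}{\operatorname{Hess}_{\mathbb H}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{center}
{\LARGE\bf The quaternionic Monge--Amp\`ere equation\\[2mm]
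on strong HKT manifolds,\\[2mm]
homogeneous spaces and nilmanifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the quaternionic Monge--Amp\`ere equation has a smooth solution, for every hyperhermitian background metric and every smooth right-hand side, on all compact strong HKT manifolds, all compact homogeneous hypercomplex manifolds and all hypercomplex nilmanifolds. On the same manifolds we prove the conjectured formula for the existence time of the HKT--Ricci flow. Both results follow from an a priori bound on the real Hessian, valid whenever the tangent bundle is nef in a quaternionic sense. No restriction is placed on the holonomy of the Obata connection, which can be all of $GL(n,\HH)$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The quaternionic Calabi problem}

Let $(M,I,J,K)$ be a compact connected hypercomplex manifold of real dimension $4n$. A Riemannian metric $g$ preserved by $I,J,K$ is called {\bf hyperhermitian}. It is encoded by the form $\Omega=\omega_J+\sqrt{-1}\,\omega_K$, of type $(2,0)$ on $(M,I)$, and it is called {\bf HKT} when $\partial\Omega=0$ (\cite{HP}, \cite{GP}).

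Alesker and Verbitsky \cite{AV} asked whether the volume form of an HKT metric can be prescribed, as in the Calabi--Yau theorem. This amounts to the {\bf quaternionic Monge--Amp\`ere equation}
\begin{equation}\label{MA}
(\Omega+\partial\partial_Ju)^n=e^{f+\kappa}\,\Omega^n,\qquad \Omega+\partial\partial_Ju>0 .
\end{equation}
Here $\partial_J=J^{-1}\bar\partial J$, the function $f$ is given, and the unknowns are a function $u$ and a constant $\kappa$. They conjectured that \eqref{MA} is solvable on HKT manifolds with holomorphically trivial canonical bundle. The problem was later posed for all HKT manifolds and for all hyperhermitian manifolds (see \cite{AS}, \cite{Sr}).

The $C^0$ estimate is known in general, by work of Alesker--Shelukhin \cite{AS} and Sroka \cite{Sr}. Smooth solutions for arbitrary $f$ have been obtained only with the help of a hyperk\"ahler metric. Alesker \cite{A} treated flat hyperk\"ahler manifolds, and Dinew and Sroka \cite{DS} all compact hyperk\"ahler manifolds. Recently Gentili and Vezzoni \cite{GV3} treated HKT metrics on locally conformally hyperk\"ahler manifolds.

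\subsection{Strong HKT manifolds, homogeneous spaces and nilmanifolds}

These theorems leave out three principal classes of hypercomplex manifolds.

An HKT manifold has a connection which preserves $g,I,J,K$ and whose torsion is a 3-form $c$. It is called {\bf strong HKT} when $dc=0$. This is the geometry of $(4,0)$-supersymmetric sigma models (\cite{HP}); hyperk\"ahler manifolds are the case $c=0$. The second class consists of the {\bf homogeneous} hypercomplex manifolds, such as those of Joyce \cite{J}. The third consists of the {\bf hypercomplex nilmanifolds} $\Gamma\backslash G$, where $G$ is a simply connected nilpotent group with a left-invariant hypercomplex structure. Barberis, Dotti and Verbitsky \cite{BDV} showed that their canonical bundle is trivial, and that they carry an HKT metric exactly when the hypercomplex structure is abelian.

For these classes only partial results are in the literature. On $SU(3)$, which is both homogeneous and strong HKT, equation \eqref{MA} was solved for data constant along a foliation of codimension 4 (\cite{GV2}). On 8-dimensional 2-step nilmanifolds with abelian hypercomplex structure it was solved for data invariant under a 3-torus (\cite{GV1}). Gentili, Trusiani and Vezzoni \cite{GTV} found continuous weak solutions on locally flat HKT manifolds with trivial canonical bundle.

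In this paper we solve the equation in all three classes. By Theorems \ref{existence}, \ref{strong} and \ref{homog}, {\em equation \eqref{MA} has a smooth solution for every hyperhermitian metric and every smooth $f$, provided that
\begin{itemize}
\item[(a)] $M$ admits a strong HKT metric, or
\item[(b)] $M$ is homogeneous, or
\item[(c)] $M$ is a hypercomplex nilmanifold.
\end{itemize}}
\noindent The background metric need not be HKT, and neither it nor $f$ is required to have any symmetry. The conclusion extends to products of such manifolds and to principal torus bundles with instanton connections over them.

\subsection{Nef tangent bundles}

The obstacle in the second order estimate is an error term coming from the curvature of the metric used to measure derivatives. In the complex case one absorbs it with a large multiple of $u$. In the quaternionic case the available third order terms are too weak for that, and one needs the error itself to be small. In \cite{A}, \cite{DS} and \cite{GV3} this is arranged through a metric which is, at least locally, parallel for the Obata connection. There is no such metric on $SU(3)$, whose Obata holonomy is $GL(2,\HH)$ (\cite{So}).

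We estimate the full real Hessian instead, regarded as a function on the total space of $TM$. Since the Monge--Amp\`ere operator is covariant under $GL(n,\HH)$, a tangent vector can then be extended with an {\em arbitrary} quaternionic linear first derivative, with no loss at the top order. What we need is a metric on $TM$ which is almost superharmonic for a suitable choice of these extensions. When such metrics exist we call $M$ {\bf nef} (Definition \ref{nef}), by analogy with \cite{DPS}.

Section \ref{PDE} solves \eqref{MA} on nef manifolds. Section \ref{examples} shows that $M$ is nef when $TM$ is a quotient, in a suitable sense, of an iterated extension of orthogonal instanton bundles. For a strong HKT manifold this bundle is $TM$ with the connection of torsion $-c$. For homogeneous spaces and nilmanifolds it is a flat bundle of infinitesimal automorphisms.

Several ingredients come from other Monge--Amp\`ere equations. Differentiating along symmetries of the operator goes back to Bedford and Taylor \cite{BT}, and its pointwise version is Krylov's method of quasiderivatives (\cite{K2}; see also \cite{DS2}). Our gradient estimate ends in the same way as B\l ocki's \cite{Bl}. The use of $|du|^2$ to absorb commutators in a real Hessian estimate follows \cite{CTW}.

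We do not prove the Alesker--Verbitsky conjecture in general. It would follow if every compact HKT manifold with trivial canonical bundle were nef, and we do not know whether this is so.

\subsection{The HKT--Ricci flow}

Let $\Ric^+(g)$ be the $J$-invariant part of the first Chern--Ricci tensor of $(g,I)$. The flow $\partial_tg_t=-\Ric^+(g_t)$ is the parabolic counterpart of \eqref{MA}. Bedulli, Gentili and Vezzoni, and Brienza and Streets, conjectured that it exists for as long as the evolving class contains a metric (see \cite{BS} and \cite[Conjecture 1.2]{GV3}). This is known on hyperk\"ahler manifolds, in real dimension 4, and on locally conformally hyperk\"ahler manifolds; we refer to \cite{GV3}. We prove it on every nef manifold (Theorem \ref{flow}), and hence in the cases (a), (b) and (c).

\section{Geometry of the tangent bundle}

Throughout, $M$ is a compact connected hypercomplex manifold of real dimension $4n$. We write $J_0=\Id$, $J_1=I$, $J_2=J$, $J_3=K$, and call a linear map {\bf $\HH$-linear} if it commutes with these operators. Sums over $p$ run from $0$ to $3$. Unlabelled norms are taken in a fixed hyperhermitian metric $g$.

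\subsection{The Obata connection: basic properties}

Let $\nabla$ be the {\bf Obata connection}, the unique torsion-free connection for which $I,J,K$ are parallel (\cite{Ob}), and let $R$ be its curvature. Geodesics and parallel transport on $M$ always refer to $\nabla$.

\begin{definition}
An {\bf instanton} is a real vector bundle on $M$ with a connection whose curvature $\mathcal R$ satisfies $\mathcal R(J_pX,J_pY)=\mathcal R(X,Y)$ for all $p$. The connection need not preserve a metric.
\end{definition}

Since $K=-JI$, the curvature of an instanton satisfies
\begin{equation}\label{inst}
\mathcal R(X,IX)+\mathcal R(JX,KX)=0 .
\end{equation}
The following facts are standard.

\begin{lemma}
The bundle $(TM,\nabla)$ is an instanton, and for all $X,v\in T_xM$
\begin{equation}\label{bisec}
\sum_pR(J_pX,v)J_pX=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $X,Y,Z$ have type $(1,0)$ for $I$. The $(1,0)$-part of the Bianchi identity for $X,\bar Y,\bar Z$ says that $R(\bar Y,\bar Z)X=0$. The operator $R(\bar Y,\bar Z)$ commutes with $J$, which exchanges types, so it vanishes. Thus $R$ has type $(1,1)$ for $I$, and likewise for $J$ and $K$.

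Applying $-I$ to the Bianchi identity for the real vectors $X,v,IX$ gives
\[
R(X,v)X+R(IX,v)IX=-I\,R(X,IX)v .
\]
Add the same identity with $JX$ in place of $X$, and use \eqref{inst}.
\end{proof}

The {\bf quaternionic Hessian} of a function $u$ is the symmetric form
\[
\Hess u\,(X,Y)=\sum_p\nabla^2u(J_pX,J_pY).
\]
It is invariant under $I,J,K$. Under the correspondence $g\mapsto\Omega$ it goes to a fixed positive multiple of $\partial\partial_Ju$. Indeed, $\partial\partial_Ju$ corresponds to the $J$-anti-invariant part of $\sqrt{-1}\,\partial\bar\partial u$ (see \cite[\S2]{GV3}), and
\[
2\sqrt{-1}\,\partial\bar\partial u\,(X,IX)=\nabla^2u(X,X)+\nabla^2u(IX,IX),
\]
because $\nabla$ is torsion-free and preserves $I$.

The eigenvalues of a hyperhermitian metric $G$ relative to $g$ are $\lambda_1,\dots,\lambda_n$, each repeated four times. We put $\det(G/g)=\lambda_1\cdots\lambda_n$. After rescaling $u$, equation \eqref{MA} reads
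\begin{equation}\label{MAreal}
G=g+\Hess u>0,\qquad \log\det(G/g)=f+\kappa .
\end{equation}

\subsection{Nef hypercomplex manifolds}

Let $X,v,b\in T_xM$, and let $\gamma_p(s)=\exp_x(sJ_pX)$. A {\bf test family} for $(X,v,b)$ consists of four vector fields $v_p(s)$ along the geodesics $\gamma_p$ such that
\begin{equation}\label{test}
v_p(0)=v,\qquad \nabla_sv_p(0)=J_pb,\qquad \sum_p\nabla_s\nabla_sv_p(0)=0 .
\end{equation}
The {\bf standard} test family is obtained by parallel transport of $v+sJ_pb$. For a smooth function $F$ on the total space of $TM$, put
\[
D_pF=\frac{d}{ds}\Big|_{s=0}F(v_p(s)),\qquad
\LL_{X,b}F=\sum_p\frac{d^2}{ds^2}\Big|_{s=0}F(v_p(s)).
\]
These numbers depend only on $F$ and $(X,v,b)$. Indeed, the vectors $\nabla_s\nabla_sv_p(0)$ enter only through the fibre derivative of $F$ at $v$, applied to their sum. If $F$ is a function on $M$, then $\LL_{X,b}F=\Hess F(X,X)$.

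We regard a Riemannian metric $q$ as the function $q(v)=q(v,v)$ on $TM$.

\begin{definition}\label{nef}
The manifold $M$ is {\bf nef} if there is a constant $A>0$ with the following property. For every $\epsilon>0$ there are a Riemannian metric $q$ and a constant $C_\epsilon$ such that, for all $x\in M$ and $X,v\in T_xM$, some vector $b\in T_xM$ with $|b|\le C_\epsilon|X||v|$ satisfies
\begin{equation}\label{nefineq}
\LL_{X,b}\,q\le\epsilon|X|^2q(v),\qquad \sum_p(D_pq)^2\le A|X|^2q(v)^2 .
\end{equation}
\end{definition}

The metric $q$ need not be hyperhermitian, and it may degenerate as $\epsilon\to0$. The definition does not depend on the choice of $g$. A product of nef manifolds is nef: take $q=q_1+q_2$ and $b=(b_1,b_2)$.

\begin{remark}
A hyperk\"ahler manifold is nef, with $q$ the hyperk\"ahler metric and $b=0$. Any other compact locally conformally hyperk\"ahler manifold is a quotient of a hyperk\"ahler cone with metric $g_C$ and radius $r$, and $q=r^{-2}g_C$ descends to it (see \cite[\S2]{GV3}). Since $\nabla^2r^2=2g_C$, we have
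\[
\Hess(r^{-2})(X,X)=8r^{-4}\Big(\sum_pdr(J_pX)^2-g_C(X,X)\Big)\le0 ,
\]
and \eqref{nefineq} holds with $b=0$. Thus Theorem \ref{existence} below contains the existence theorems of \cite{A}, \cite{DS} and \cite{GV3}.
\end{remark}

\section{The Monge--Amp\`ere equation on nef manifolds}\label{PDE}

\subsection{Differentiating the equation}

We treat the elliptic and parabolic equations together. Let $\chi_t$ be a smooth family of hyperhermitian metrics and $f$ a smooth function on $M\times[0,T_0]$. Rescaling the reference metric, we assume that $g\le\chi_t$. Let $u$ be a smooth function on $M\times[0,T_1]$, where $T_1\le T_0$, such that
\begin{equation}\label{gen}
\begin{gathered}
G=\chi_t+\Hess u>0,\qquad \log\det(G/\chi_t)=f+\dot u,\\
0\le u\le C_0,\qquad |\dot u|\le C_0 .
\end{gathered}
\end{equation}
The {\bf elliptic case} is the one where nothing depends on $t$.

The letter $C$ denotes constants depending only on $M$, $g$, the family $\chi_t$, the bound $C_0$ and the $C^2(M)$-norms of the functions $f(\cdot,t)$. Outside the elliptic case they may also depend on the $C^2$-norm of $u(\cdot,0)$.

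Fix $(x,t)$. Diagonalizing $G$ with respect to $g$, choose $X_1,\dots,X_n\in T_xM$ so that the $4n$ vectors $e_a=J_pX_i$, $a=(i,p)$, are $G$-orthonormal and $g$-orthogonal. Put
\[
\tau=\sum_i|X_i|^2=\sum_i\lambda_i^{-1},\qquad S=\sum_a|\nabla_{e_a}du|^2 .
\]
By \eqref{gen}, the product $\lambda_1\cdots\lambda_n$ lies between two positive constants. Hence
\begin{equation}\label{tau}
\tau\ge C^{-1},\qquad \lambda_i\le C\tau^{n-1}.
\end{equation}

Given $v,b_1,\dots,b_n\in T_xM$ and a time-dependent function $F$ on $TM$, put
\[
\LL F=\sum_i\LL_{X_i,b_i}F,\qquad PF=\LL F-\partial_tF ,
\]
all evaluated at $v$. Let $DF\in\mathbb R^{4n}$ be the vector of the first derivatives $D_pF$ for the $n$ triples $(X_i,v,b_i)$. Then
\[
P(FF')=F\,PF'+F'\,PF+2\langle DF,DF'\rangle .
\]
At a maximum of $F$ on $TM\times[0,T_1]$ we have $PF\le0$ for any choice of the $b_i$, provided that $t>0$ or that we are in the elliptic case. Also,
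\begin{equation}\label{Pu}
Pu=n-\sum_i\chi_t(X_i,X_i)-\dot u\le n+C_0-\tau .
\end{equation}

We shall apply $P$ to the functions
\[
F_1(v)=du(v),\qquad F_2(v)=\nabla^2u(v,v).
\]
The point of the next lemma is that, whatever the $b_i$, the first estimate has no term of size $\tau|du|$ and the second has no term of size $\tau|\nabla^2u|$.

\begin{lemma}\label{diff}
Suppose that $|v|\le C'$ and $|b_i|\le C'|X_i|$. Then, with $C$ depending also on $C'$,
\begin{align}
|PF_1|&\le C\tau,\label{PF1}\\
PF_2&\ge-C(1+|du|)\tau-C\sqrt{\tau S}.\label{PF2}
\end{align}
\end{lemma}

\begin{proof}
Let $\beta$ be the $\HH$-linear endomorphism of $T_xM$ with $\beta X_i=b_i$. Since the $e_a$ are $g$-orthogonal, $|\beta|\le C$. Let $\gamma(r)=\exp_x(rv)$, and let $e_a(r)$ be the parallel transport of $e_a+r\beta e_a$ to $\gamma(r)$. Because $\beta$ is $\HH$-linear, this frame is again of the form $J_pX_i(r)$. Put
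\[
\phi(r)=\sum_a\nabla^2u\big(e_a(r),e_a(r)\big)=\sum_i\Hess u\big(X_i(r),X_i(r)\big).
\]

{\em Step 1: the derivatives of $\phi$.} Let $\mathcal G(r)$ and $\mathcal X(r)$ be the real Gram matrices of the frame $e_a(r)$ for $G$ and for $\chi_t$. Then $\mathcal G(0)=\Id$, and
\[
\tfrac14\tr\mathcal G=\phi+\tfrac14\tr\mathcal X,\qquad
\tfrac14\log\det\mathcal G=(f+\dot u)\circ\gamma+\tfrac14\log\det\mathcal X .
\]
At $r=0$, the first two derivatives of $\tr\mathcal X$ are $O(\tau)$. Those of $\log\det\mathcal X$ are $O(1)$, because $\det\mathcal X(r)/\det\mathcal X(0)$ is unchanged when $e_a$ is replaced by a $g$-orthonormal basis and $\beta$ is kept fixed. Moreover, at $r=0$,
\[
(\log\det\mathcal G)'=\tr\mathcal G',\qquad
(\log\det\mathcal G)''=\tr\mathcal G''-\tr\big((\mathcal G')^2\big)\le\tr\mathcal G'' .
\]
Since $\gamma$ is a geodesic and $\tau\ge C^{-1}$, we obtain
\begin{equation}\label{phi}
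|\phi'(0)-\partial_tF_1|\le C\tau,\qquad \phi''(0)-\partial_tF_2\ge-C\tau .
\end{equation}

{\em Step 2: first derivatives.} In $\nabla^ku$, the first argument is the direction of the last differentiation. The tensor $\nabla^3u$ is symmetric in its last two arguments, and
\begin{equation}\label{ricci}
\nabla^3u(Y,Z,W)=\nabla^3u(Z,Y,W)-du\big(R(Y,Z)W\big).
\end{equation}
Together with \eqref{bisec}, this gives
\begin{equation}\label{third}
\sum_a\nabla^3u(e_a,e_a,v)=\sum_a\nabla^3u(v,e_a,e_a)
\end{equation}
for every vector $v$ and every frame of the form $J_pX_i$. Using the standard test families, we find
\[
\LL F_1=\sum_a\Big(\nabla^3u(e_a,e_a,v)+2\nabla^2u(e_a,\beta e_a)\Big)=\phi'(0).
\]
Now \eqref{PF1} follows from \eqref{phi}.

{\em Step 3: second derivatives.} In the same way,
\begin{align*}
\LL F_2&=\sum_a\Big(\nabla^4u(e_a,e_a,v,v)+4\nabla^3u(e_a,v,\beta e_a)+2\nabla^2u(\beta e_a,\beta e_a)\Big),\\
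\phi''(0)&=\sum_a\Big(\nabla^4u(v,v,e_a,e_a)+4\nabla^3u(v,e_a,\beta e_a)+2\nabla^2u(\beta e_a,\beta e_a)\Big).
\end{align*}
For $e=e_a$, the derivative of \eqref{ricci} and the Ricci identity for $\nabla^2u$ give
\begin{align*}
\nabla^4u(e,e,v,v)&=\nabla^4u(e,v,e,v)-\nabla^2u\big(e,R(e,v)v\big)-du\big((\nabla_eR)(e,v)v\big),\\
\nabla^4u(e,v,e,v)&=\nabla^4u(v,e,e,v)-\nabla^2u\big(R(e,v)e,v\big)-\nabla^2u\big(e,R(e,v)v\big).
\end{align*}
The terms $\nabla^2u(R(e_a,v)e_a,v)$ sum to zero by \eqref{bisec}. Differentiating \eqref{third} along $\gamma$, with all vectors parallel, gives
\[
\sum_a\nabla^4u(v,e_a,e_a,v)=\sum_a\nabla^4u(v,v,e_a,e_a).
\]
Applying \eqref{ricci} to the third order terms, we conclude that
\begin{align*}
\LL F_2=\phi''(0)&-2\sum_a\nabla^2u\big(e_a,R(e_a,v)v\big)\\
&-\sum_adu\big((\nabla_{e_a}R)(e_a,v)v+4R(e_a,v)\beta e_a\big).
\end{align*}
Since $\sum_a|e_a|^2=4\tau$, the first sum is $O(\sqrt{\tau S})$ and the second is $O(\tau|du|)$. Hence \eqref{PF2} follows from \eqref{phi}.
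\end{proof}

\subsection{The gradient and the real Hessian}

\begin{theorem}\label{estimate}
If $M$ is nef, every solution of \eqref{gen} satisfies
\[
|du|+|\nabla^2u|\le C,\qquad C^{-1}g\le G\le Cg .
\]
\end{theorem}

\begin{proof}
{\em Step 1: a barrier on $TM$.} Let $A$ be the constant of Definition \ref{nef}, and put
\[
\Lambda=2A+1,\qquad k(u)=2-e^{-\Lambda u},\qquad \delta=\tfrac14\Lambda e^{-\Lambda C_0}.
\]
On $[0,C_0]$ we have $1\le k\le2$, $4\delta\le k'\le\Lambda$ and $k''=-\Lambda k'$. Fix a metric $q$ as in Definition \ref{nef} for $\epsilon=\delta/2$. This choice depends only on $M$, $g$ and $C_0$. Put $N=k(u)\,q$.

Consider a vector $v$ with $q(v)=1$, and let $b_i$ be the vector given by Definition \ref{nef} for the pair $(X_i,v)$. From now on $P$ and $D$ refer to this choice, to which Lemma \ref{diff} applies. We have $\LL q\le\epsilon\tau$ and $|Dq|^2\le A\tau$, so
\[
2|\langle Du,Dq\rangle|\le\tfrac12\tau+2A|Du|^2 .
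\]
By \eqref{Pu},
\begin{align*}
PN&=k\LL q+2k'\langle Du,Dq\rangle+k'Pu+k''|Du|^2\\
&\le\delta\tau+k'\big(n+C_0-\tfrac12\tau-|Du|^2\big).
\end{align*}
Therefore
\begin{equation}\label{barrier}
PN\le-\delta\big(\tau+|Du|^2\big)+C .
\end{equation}

{\em Step 2: the gradient.} The function $F_1^2/N$ is homogeneous of degree zero in $v$, so it attains its maximum $m$ at some $(x,t,v)$ with $q(v)=1$. Outside the elliptic case, a maximum at $t=0$ is controlled by the initial data, and we disregard this possibility here and in Step 3.

The function $F_1^2-mN$ has a maximum at this point, and $m\le F_1^2\le2m$ there. By \eqref{PF1} and \eqref{barrier},
\[
0\ge2F_1\,PF_1-m\,PN\ge-C\sqrt m\,\tau+m\delta\big(\tau+|Du|^2\big)-Cm .
\]
Either $m\le C$, or the first term is absorbed by $m\delta\tau/2$ and we get $\tau+|Du|^2\le C$. In the second case \eqref{tau} gives $G\le Cg$ at the point. Since $|Du|$ is the $G$-norm of $du$, it follows that $|du|\le C$ there, and again $m\le C$. Thus $|du|\le C$ everywhere.

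{\em Step 3: the Hessian.} Put $\psi=|du|^2$, and let $w$ be the $g$-gradient of $u$. The derivatives of $g$ and the vector $w$ are bounded, so
\[
P\psi=2S+2\Big(\sum_a\nabla^3u(e_a,e_a,w)-d\dot u(w)\Big)+O\big(\sqrt{\tau S}+\tau\big).
\]
The expression in large brackets is $O(\tau)$, by \eqref{PF1} applied at the vector $w$ with all $b_i=0$. Consequently,
\begin{equation}\label{psi}
P\psi\ge S-C\tau,\qquad |D\psi|\le C\big(\sqrt S+\sqrt\tau\big),\qquad |DN|\le C\sqrt\tau .
\end{equation}

Now let $m$ be the maximum of $F_2/N+\psi$, attained at $(x,t,v)$ with $q(v)=1$. Let $\mu=m-\psi=F_2/N$ at this point. It suffices to bound $\mu$ from above, so assume $\mu>0$. The function $F_2+(\psi-m)N$ has a maximum at our point. By \eqref{PF2}, \eqref{barrier} and \eqref{psi},
\begin{align*}
0&\ge PF_2+N\,P\psi+2\langle D\psi,DN\rangle-\mu\,PN\\
&\ge S-C\sqrt{\tau S}-C\tau+\mu(\delta\tau-C)\\
&\ge\tfrac12S+(\delta\mu-C)\tau-C\mu .
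\end{align*}
Either $\mu\le C$, or $S+\delta\mu\tau\le C\mu$. In the second case $\tau\le C$, so $|e_a|\ge C^{-1}$ for all $a$, by \eqref{tau}. Then
\[
\mu^2\le C|\nabla^2u|^2\le CS\le C\mu ,
\]
and again $\mu\le C$.

We have shown that $\nabla^2u(v,v)\le C|v|^2$ everywhere. The four numbers $\nabla^2u(J_pv,J_pv)$ have sum at least $-\chi_t(v,v)$, so each of them is also at least $-C|v|^2$. Hence $|\nabla^2u|\le C$ and $G\le Cg$. The lower bound on $G$ follows from the lower bound on its determinant.
\end{proof}

\begin{remark}\label{higher}
Higher order estimates now follow from the standard theory. The left side of the equation in \eqref{gen} is $\frac14\tr\log(\chi_t^{-1}G)$, and the eigenvalues of $\chi_t^{-1}G$ lie in a fixed compact interval of $(0,\infty)$. Replace $\log$ by a smooth concave function on $\mathbb R$ which agrees with it on this interval and whose derivative lies between two positive constants. The map $Q\mapsto\sum_pQ(J_p\cdot,J_p\cdot)$ preserves semipositivity and multiplies the trace by 4. So in local coordinates we get an operator which is smooth, concave and uniformly elliptic in the real Hessian of $u$. The Evans--Krylov theorem (\cite[Theorem 17.14]{GT}, and \cite{K1} in the parabolic case) turns the bounds of Theorem \ref{estimate} into an interior $C^{2,\alpha}$ bound. Schauder estimates then bound all derivatives of $u$ in terms of those of the data, away from $t=0$ in the parabolic case.
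\end{remark}

\subsection{Existence of solutions}

We use the following result of Sroka \cite[Theorem 1.1]{Sr}. On a compact connected hyperhermitian manifold, the oscillation of a smooth solution of \eqref{MAreal} is bounded in terms of $(M,I,J,K,g)$ and $\sup|f+\kappa|$.

\begin{theorem}\label{existence}
Let $M$ be a compact connected nef hypercomplex manifold. For every hyperhermitian metric $g$ and every $f\in C^\infty(M)$, equation \eqref{MA} has a smooth solution $(u,\kappa)$. It is unique up to adding a constant to $u$.
\end{theorem}

\begin{proof}
Consider \eqref{MAreal} with $sf$ in place of $f$, for $s\in[0,1]$. For $s=0$ it is solved by $(0,0)$.

The linearization at a solution is $(w,\kappa')\mapsto\LL w-\kappa'$, where $\LL w=\sum_i\Hess w(X_i,X_i)$. The operator $\LL:C^{2,\alpha}\to C^\alpha$ is elliptic of index zero and has no zeroth order term. By the maximum principle, its kernel consists of the constants and its image contains no non-zero constant. So the linearization is surjective. By the implicit function theorem and elliptic regularity, the set of $s$ admitting a smooth solution is open.

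Evaluating the equation at a maximum and at a minimum of $u$ gives $|\kappa|\le\sup|f|$. Normalize $\inf u=0$. Sroka's estimate, Theorem \ref{estimate} and Remark \ref{higher} bound all derivatives of $u$, and bound $G$ from below, uniformly in $s$. So the set is also closed, and it contains $s=1$.

Given two solutions, comparison at the extrema of their difference shows that the constants $\kappa$ agree. The difference then solves a linear elliptic equation without zeroth order term, so it is constant.
\end{proof}

The Chern--Ricci form is $-\sqrt{-1}\,\partial\bar\partial$ of the logarithm of the volume form. Multiplying $\Ric^+$ by a universal positive constant, we may therefore assume that
\begin{equation}\label{ric}
\Ric^+(G)=\Ric^+(g)-\Hess\log\det(G/g).
\end{equation}
Theorem \ref{existence} gives the following form of the Calabi--Yau theorem.

\begin{corollary}\label{CY}
Let $g$ be a hyperhermitian metric on a nef manifold. Every volume form is, up to a constant factor, the volume form of a unique metric $G=g+\Hess u$. Every tensor $\Ric^+(g)-\Hess f$ equals $\Ric^+(G)$ for such a metric. If $g$ is HKT, so is $G$.
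\end{corollary}

\subsection{The existence time of the flow}

\begin{theorem}\label{flow}
Let $g_0$ be a hyperhermitian metric on a compact connected nef manifold. The maximal solution of $\partial_tg_t=-\Ric^+(g_t)$ starting at $g_0$ is defined exactly on $[0,T)$, where
\[
T=\sup\big\{t\ge0:\ g_0-t\Ric^+(g_0)+\Hess w>0\ \text{ for some }w\in C^\infty(M)\big\}.
\]
\end{theorem}

\begin{proof}
By \eqref{ric}, the flow is equivalent to the scalar parabolic equation
\[
g_t=g_0-t\Ric^+(g_0)+\Hess\phi>0,\qquad \dot\phi=\log\det(g_t/g_0),\qquad\phi(\cdot,0)=0 .
\]
It has a maximal solution on some $[0,T_*)$ with $0<T_*\le T$. Suppose that $T_*<T$. Choose $T_0>T_*$ and $w$ with $g_0-T_0\Ric^+(g_0)+\Hess w>0$, and put
\[
\chi_t=g_0-t\Ric^+(g_0)+\frac t{T_0}\Hess w,\qquad u=\phi-\frac t{T_0}w .
\]
The family $\chi_t$ is affine in $t$ and positive on $[0,T_0]$. We have $g_t=\chi_t+\Hess u$ and $\log\det(g_t/\chi_t)=f+\dot u$, where $f=w/T_0-\log\det(\chi_t/g_0)$. The maximum principle gives $|u|\le T_0\sup|f|$.

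We bound $\dot u$ by the argument of Tian and Zhang \cite{TZ}. Differentiating $\dot u=\log\det(g_t/g_0)-w/T_0$ in time gives $P\dot u=-\sum_i\dot\chi(X_i,X_i)$. With the equality in \eqref{Pu}, this yields
\begin{align*}
P(t\dot u-u-nt)&=\sum_i\chi_0(X_i,X_i)>0,\\
P\big((T_0-t)\dot u+u+nt\big)&=-\sum_i\chi_{T_0}(X_i,X_i)<0 .
\end{align*}
So $t\dot u$ is bounded above and $(T_0-t)\dot u$ is bounded below. Since $u$ is smooth near $t=0$ and $T_*<T_0$, the function $\dot u$ is bounded on $[0,T_*)$.

After adding a constant to $u$, Theorem \ref{estimate} applies on every $[0,T_1]\subset[0,T_*)$, with constants independent of $T_1$. By Remark \ref{higher}, $g_t$ converges smoothly to a metric as $t\to T_*$. The flow then extends past $T_*$, a contradiction.
\end{proof}

\section{Instantons and nef manifolds}\label{examples}

\subsection{Anchored instantons}

\begin{definition}
An {\bf anchor} on an instanton $\A$ is a bundle map $\rho:\A\to TM$ such that
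\[
\nabla_{J_pX}\rho=J_p\nabla_X\rho\qquad\text{for all $X$ and $p$}.
\]
The derivative is taken using the connection of $\A$ and the Obata connection.
\end{definition}

\begin{lemma}\label{harmonic}
An anchor satisfies $\sum_p\nabla^2_{J_pX,J_pX}\rho=0$.
\end{lemma}

\begin{proof}
Differentiating the definition gives $\nabla^2_{Y,IX}\rho=I\nabla^2_{Y,X}\rho$. Hence
\[
I\big(\nabla^2_{X,X}\rho+\nabla^2_{IX,IX}\rho\big)=\nabla^2_{X,IX}\rho-\nabla^2_{IX,X}\rho=\mathcal R(X,IX)\rho ,
\]
where $\mathcal R$ is the curvature of the instanton $\operatorname{Hom}(\A,TM)$. Add the same identity for $JX$ and use \eqref{inst}.
\end{proof}

\begin{definition}
A bundle with connection is {\bf distal} if it has a filtration by parallel subbundles whose successive quotients admit parallel Euclidean metrics. A real representation of a group is distal if it has an invariant filtration with orthogonal quotients.
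\end{definition}

\begin{lemma}\label{almost}
Let $\A$ be a distal bundle on $M$. For every $\epsilon>0$ it has a metric $h$ such that, for all $X$ and $\xi$,
\[
|(\nabla_Xh)(\xi,\xi)|\le\epsilon|X|\,h(\xi,\xi),\qquad
|(\nabla^2_{X,X}h)(\xi,\xi)|\le\epsilon|X|^2h(\xi,\xi).
\]
\end{lemma}

\begin{proof}
Split the filtration smoothly, $\A=\bigoplus_j\A_j$. The connection becomes $\nabla^0+\theta$, where $\nabla^0$ preserves each $\A_j$ and a metric $h_j$ on it, and the 1-form $\theta$ maps $\A_j$ to $\bigoplus_{i<j}\A_i$. For $0<\eta<1$ the metric $h=\sum_j\eta^{-2j}h_j$ is $\nabla^0$-parallel. In the operator norm of $h$, both $\theta$ and $\nabla^0\theta$ are $O(\eta)$. Take $\eta$ small.
\end{proof}

A map between hypercomplex manifolds is {\bf triholomorphic} if its differential is $\HH$-linear.

\begin{theorem}\label{criterion}
Let $\pi:M\to B$ be a triholomorphic submersion, where $B$ is nef or a point. Suppose that $M$ carries a distal instanton $\A$ with an anchor $\rho$ whose image is $\ker d\pi$. Then $M$ is nef.
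\end{theorem}

\begin{proof}
The tensor $Q=\nabla d\pi$, formed with the two Obata connections, is symmetric and $\HH$-linear in each argument. Thus $Q(IX,JY)$ equals both $IJ\,Q(X,Y)$ and $JI\,Q(X,Y)$, and $Q=0$. In particular, $\pi$ maps geodesics to geodesics. Choose an $\HH$-linear splitting $\sigma:\pi^*TB\to TM$ of $d\pi$. Since $d\pi$ is parallel, the covariant derivatives of $\sigma$ and $\rho$ take values in $\ker d\pi$. Scale the reference metric of $B$ so that $|d\pi(X)|\le|X|$, and let $A_B$ be the constant of Definition \ref{nef} for $B$.

Fix $\epsilon\in(0,1)$. Choose $q_B$ as in Definition \ref{nef} and $h$ as in Lemma \ref{almost}. For $\eta\in(0,1)$, define a Riemannian metric on $M$ by
\[
q(v)=\min\big\{\eta^2h(\xi,\xi)+q_B(w):\ v=\rho\xi+\sigma w\big\}.
\]
This is the quotient metric for the surjection $\A\oplus\pi^*TB\to TM$. In what follows, the constants $C_\epsilon$ do not depend on $\eta$.

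Let $X,v\in T_xM$, and let $(\xi,w)$ realize the minimum. Let $b_B$ be given by Definition \ref{nef} for $(d\pi(X),w)$, and let $w_p(s)$ be the corresponding standard test family on $B$. Put
\[
b=(\nabla_X\rho)\xi+\sigma b_B .
\]
We look for a test family for $(X,v,b)$ of the form
\[
v_p(s)=\rho\,\xi_p(s)+\sigma\,w_p(s),
\]
where $\xi_p(s)$ is the parallel transport of $\xi+s\alpha_p+\frac12s^2\alpha$ along $\gamma_p$, for some $\alpha_p,\alpha\in\A_x$. Since $\rho$ is an anchor,
\[
\nabla_sv_p(0)=J_pb+\rho\alpha_p+(\nabla_{J_pX}\sigma)w .
\]
By Lemma \ref{harmonic}, the vector $\xi$ does not contribute to the sum of the second derivatives, which is
\[
4\rho\alpha+\sum_p\Big(2(\nabla_{J_pX}\rho)\alpha_p+(\nabla^2_{J_pX,J_pX}\sigma)w+2(\nabla_{J_pX}\sigma)J_pb_B\Big).
\]
All the unwanted terms lie in $\ker d\pi=\rho(\A)$. So we can choose first $\alpha_p$ and then $\alpha$ such that \eqref{test} holds, with
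\[
|\alpha_p|_h\le C_\epsilon|X||w|,\qquad|\alpha|_h\le C_\epsilon|X|^2|w| .
\]
(When $B$ is a point, $\alpha_p=\alpha=0$.)

By the definition of $q$,
\[
q(v_p(s))\le \eta^2h\big(\xi_p(s),\xi_p(s)\big)+q_B(w_p(s)),
\]
with equality at $s=0$. At $s=0$ the first derivatives of the two sides therefore agree, and the second derivative of the left side is at most that of the right side. We have $\eta|\xi|_h\le\sqrt{q(v)}$ and $|w|\le C_\epsilon\sqrt{q(v)}$. So the terms containing $\alpha_p$ or $\alpha$ contribute at most $C_\epsilon\eta|X|q(v)$ to the first derivatives, and at most $C_\epsilon\eta|X|^2q(v)$ to the second. It follows that
\[
|D_pq|\le\big(\epsilon+C_\epsilon\eta+\sqrt{A_B}\big)|X|\,q(v),\qquad
\LL_{X,b}\,q\le(5\epsilon+C_\epsilon\eta)|X|^2q(v).
\]
Choose $\eta$ with $C_\epsilon\eta\le\epsilon$. Then \eqref{nefineq} holds with $6\epsilon$ in place of $\epsilon$, and with $A=4(2+\sqrt{A_B})^2$, which is independent of $\epsilon$. Finally, once $\epsilon$ and $\eta$ are fixed, $|b|$ is bounded by a constant times $|X||v|$.
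\end{proof}

\subsection{Strong HKT manifolds}

Let $g$ be an HKT metric with torsion 3-form $c$ and Levi-Civita connection $\nabla^g$. Consider the two metric connections
\[
g(\nabla^\pm_XY,Z)=g(\nabla^g_XY,Z)\pm\tfrac12c(X,Y,Z).
\]
The Bismut connection $\nabla^+$ preserves $I,J,K$, whereas $\nabla^-$ in general does not. When $dc=0$, their curvatures satisfy Bismut's identity (\cite{Bi})
\begin{equation}\label{bismut}
g\big(R^-(X,Y)Z,W\big)=g\big(R^+(Z,W)X,Y\big).
\end{equation}

\begin{theorem}\label{strong}
A compact hypercomplex manifold which admits a strong HKT metric is nef.
\end{theorem}

\begin{proof}
Let $\A=(TM,\nabla^-)$. It is distal, because $\nabla^-g=0$. The operator $R^+(Z,W)$ commutes with the isometries $J_p$, so \eqref{bismut} gives the well-known fact that $\A$ is an instanton.

We claim that $\rho=\Id:\A\to(TM,\nabla)$ is an anchor. Since $c$ is skew-symmetric, $\nabla^-_Xv=\nabla^+_vX+[X,v]$ for all vector fields $X,v$. Since $\nabla$ is torsion-free,
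\[
(\nabla_X\rho)v=\nabla_Xv-\nabla^-_Xv=\nabla_vX-\nabla^+_vX .
\]
Both $\nabla$ and $\nabla^+$ preserve $I,J,K$, so the right side is $\HH$-linear in $X$. This proves the claim, and Theorem \ref{criterion} applies with $B$ a point.
\end{proof}

\subsection{Homogeneous spaces and nilmanifolds}

Let $\xi$ be a vector field whose flow is triholomorphic. As $\nabla$ is torsion-free and preserves $J_p$,
\begin{equation}\label{field}
0=[\xi,J_pX]-J_p[\xi,X]=J_p\nabla_X\xi-\nabla_{J_pX}\xi .
\end{equation}
So a local system of such vector fields is a flat instanton, and evaluation at points is an anchor on it.

\begin{theorem}\label{homog}
Let a Lie group $G$ act transitively on a hypercomplex manifold $\widetilde M$ by triholomorphic maps. Let $\Gamma\subset G$ act freely and properly discontinuously, with compact quotient $M=\Gamma\backslash\widetilde M$. If the adjoint representation of $\Gamma$ on $\mathfrak g$ is distal, then $M$ is nef. In particular, the following manifolds are nef:
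\begin{itemize}
\item[(i)] compact homogeneous hypercomplex manifolds;
\item[(ii)] hypercomplex nilmanifolds, abelian or not;
\item[(iii)] solvmanifolds $\Gamma\backslash G$ with a left-invariant hypercomplex structure, where all $\operatorname{ad}_\xi$, $\xi\in\mathfrak g$, have purely imaginary eigenvalues.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\A=\Gamma\backslash(\widetilde M\times\mathfrak g)$ be the flat bundle defined by $\Ad$. It is a distal instanton. The infinitesimal action $\widetilde M\times\mathfrak g\to T\widetilde M$ is equivariant and surjective, so it descends to a surjection $\rho:\A\to TM$. By \eqref{field}, $\rho$ is an anchor, and Theorem \ref{criterion} applies with $B$ a point.

In case (i), take $\Gamma$ trivial. In cases (ii) and (iii), let $G$ act on $\widetilde M=G$ by left translations. For nilpotent $G$, the adjoint action is trivial on the quotients of the lower central series. In case (iii), Lie's theorem gives an invariant filtration of $\mathfrak g$ whose quotients are trivial lines, or planes on which $G$ acts by rotations.
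\end{proof}

\begin{corollary}
Let $g$ be any hyperhermitian metric on a hypercomplex nilmanifold. There is a unique metric $G=g+\Hess u$ whose $(2,0)$-form $\Omega_G$ has left-invariant top power. The form $\Omega_G^n$ is holomorphic, so $G$ is Chern--Ricci flat.
\end{corollary}

\begin{proof}
Apply Corollary \ref{CY} to the volume form of a left-invariant hyperhermitian metric. By \cite{BDV}, left-invariant $(2n,0)$-forms on a nilmanifold are holomorphic.
\end{proof}

\begin{corollary}
Let $\pi:M\to B$ be a triholomorphic submersion onto a nef manifold. If its fibres are the orbits of a triholomorphic action of a Lie group, then $M$ is nef.
\end{corollary}

\begin{proof}
Apply Theorem \ref{criterion} to the trivial bundle $M\times\mathfrak g$, using \eqref{field}.
\end{proof}

This applies to a principal $T^{4k}$-bundle over a nef manifold, with a connection whose curvature is invariant under $I,J,K$. The hypercomplex structure is lifted from the base on horizontal vectors and is constant on the Lie algebra of the torus (see \cite{Sw}). The construction can be iterated.

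\subsection{A hypercomplex manifold which is not nef}

We finish by showing that the hypothesis on $\Ad(\Gamma)$ cannot be dropped from Theorem \ref{homog}, even when the canonical bundle is trivial.

Let $U\in SL(2,\Z)$ have eigenvalues $e^{\pm\ell}$, $\ell>0$. It acts triholomorphically on the torus $T^8=\HH^2/\Z^8$. Let $M=(\HH\times T^8)/\Z^4$, where $1\in\Z^4\subset\HH$ acts by $(z,y)\mapsto(z+1,Uy)$, and $i,j,k$ act by translations of $z$. This is a solvmanifold with a left-invariant hypercomplex structure. Its Obata connection is flat, and its canonical bundle is trivial because $\det U=1$.

\begin{proposition}
The manifold $M$ is not nef.
\end{proposition}

\begin{proof}
Let $\zeta$ be a non-zero real linear combination of the $\HH$-valued forms $dy_1,dy_2$ with $U^*\zeta=e^{-\ell}\zeta$. It is parallel and $\HH$-linear. With $x_0=\operatorname{Re}z$, the function $F(v)=e^{2\ell x_0}|\zeta(v)|^2$ descends to $TM$. For $X=\partial/\partial x_0$ and any $b$,
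\[
\LL_{X,b}F=e^{2\ell x_0}\Big(4\ell^2|\zeta(v)|^2+8\ell\langle\zeta(v),\zeta(b)\rangle+8|\zeta(b)|^2\Big)\ge2\ell^2F(v).
\]
Let $q$ be any Riemannian metric, and let $v\ne0$ maximize $F/q$, with maximum $m>0$. Then $\LL_{X,b}(F-mq)\le0$ at $v$, so $\LL_{X,b}\,q\ge2\ell^2q(v)$ for every $b$. This contradicts \eqref{nefineq} for small $\epsilon$.
\end{proof}

Hence any proof that HKT manifolds with trivial canonical bundle are nef has to use the HKT condition.

{\small
\begin{thebibliography}{CTW}

\bibitem[A]{A} S. Alesker, {\em Solvability of the quaternionic Monge--Amp\`ere equation on compact manifolds with a flat hyperK\"ahler metric}, Adv. Math. 241 (2013).

\bibitem[AS]{AS} S. Alesker, E. Shelukhin, {\em A uniform estimate for general quaternionic Calabi problem (with appendix by Daniel Barlet)}, Adv. Math. 316 (2017).

\bibitem[AV]{AV} S. Alesker, M. Verbitsky, {\em Quaternionic Monge--Amp\`ere equation and Calabi problem for HKT-manifolds}, Israel J. Math. 176 (2010).

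\bibitem[BDV]{BDV} M. L. Barberis, I. G. Dotti, M. Verbitsky, {\em Canonical bundles of complex nilmanifolds, with applications to hypercomplex geometry}, Math. Res. Lett. 16 (2009); arXiv:0712.3863.

\bibitem[BT]{BT} E. Bedford, B. A. Taylor, {\em The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976).

\bibitem[Bi]{Bi} J.-M. Bismut, {\em A local index theorem for non K\"ahler manifolds}, Math. Ann. 284 (1989).

\bibitem[Bl]{Bl} Z. B\l ocki, {\em A gradient estimate in the Calabi--Yau theorem}, Math. Ann. 344 (2009).

\bibitem[BS]{BS} B. Brienza, J. Streets, {\em Hermitian curvature flow and HKT geometry}, arXiv:2608.14358.

\bibitem[CTW]{CTW} J. Chu, V. Tosatti, B. Weinkove, {\em The Monge--Amp\`ere equation for non-integrable almost complex structures}, J. Eur. Math. Soc. 21 (2019).

\bibitem[DPS]{DPS} J.-P. Demailly, T. Peternell, M. Schneider, {\em Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994).

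\bibitem[DS1]{DS} S. Dinew, M. Sroka, {\em On the Alesker--Verbitsky conjecture on hyperK\"ahler manifolds}, Geom. Funct. Anal. 33 (2023).

\bibitem[DS2]{DS2} S. Dinew, M. Sroka, {\em A priori estimates for the complex Monge--Amp\`ere equation after Krylov}, arXiv:2507.21729.

\bibitem[GTV]{GTV} G. Gentili, A. Trusiani, L. Vezzoni, {\em Continuous solutions to the quaternionic Monge--Amp\`ere equation on locally flat HKT manifolds}, arXiv:2609.21528.

\bibitem[GV1]{GV1} G. Gentili, L. Vezzoni, {\em The quaternionic Calabi conjecture on abelian hypercomplex nilmanifolds viewed as tori fibrations}, Int. Math. Res. Not. (2022); arXiv:2006.05773.

\bibitem[GV2]{GV2} G. Gentili, L. Vezzoni, {\em A remark on the quaternionic Monge--Amp\`ere equation on foliated manifolds}, Proc. Amer. Math. Soc. 151 (2023).

\bibitem[GV3]{GV3} G. Gentili, L. Vezzoni, {\em HKT geometry on locally conformally hyperk\"ahler manifolds}, arXiv:2610.07897.

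\bibitem[GT]{GT} D. Gilbarg, N. S. Trudinger, {\em Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[GP]{GP} G. Grantcharov, Y. S. Poon, {\em Geometry of hyper-K\"ahler connections with torsion}, Comm. Math. Phys. 213 (2000).

\bibitem[HP]{HP} P. S. Howe, G. Papadopoulos, {\em Twistor spaces for hyper-K\"ahler manifolds with torsion}, Phys. Lett. B 379 (1996).

\bibitem[J]{J} D. Joyce, {\em Compact hypercomplex and quaternionic manifolds}, J. Differential Geom. 35 (1992).

\bibitem[K1]{K1} N. V. Krylov, {\em Boundedly nonhomogeneous elliptic and parabolic equations}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem[K2]{K2} N. V. Krylov, {\em Smoothness of the payoff function for a controllable diffusion process in a domain}, Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989).

\bibitem[Ob]{Ob} M. Obata, {\em Affine connections on manifolds with almost complex, quaternion or Hermitian structure}, Japan. J. Math. 26 (1956).

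\bibitem[So]{So} A. Soldatenkov, {\em Holonomy of the Obata connection on $SU(3)$}, Int. Math. Res. Not. (2012).

\bibitem[Sr]{Sr} M. Sroka, {\em Sharp uniform bound for the quaternionic Monge--Amp\`ere equation on hyperhermitian manifolds}, Calc. Var. Partial Differential Equations 63 (2024); arXiv:2211.00959.

\bibitem[Sw]{Sw} A. Swann, {\em Twisting Hermitian and hypercomplex geometries}, Duke Math. J. 155 (2010).

\bibitem[TZ]{TZ} G. Tian, Z. Zhang, {\em On the K\"ahler--Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B 27 (2006).

\end{thebibliography}
}

\end{document}
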